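\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\e}{\epsilon}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\jr}{\langle r\rangle}
\newcommand{\jm}{\langle m\rangle}
\newcommand{\les}{\preccurlyeq}
\newcommand{\diag}{\operatorname{diag}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Failure of the vortex motion law]{Failure of the vortex motion law for the Ginzburg-Landau-Schr\"odinger equation with bounded excess energy}
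\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Vortices of the Ginzburg-Landau-Schr\"odinger equation are known to follow the Hamiltonian flow of the renormalized energy as $\e\to0$, provided that the excess energy of the data tends to zero. We show that this hypothesis cannot be replaced by boundedness, or even smallness, of the excess energy. In the unit disc, with Dirichlet data independent of $\e$, we construct solutions with excess energy of order $\delta$ whose single vortex should move with speed $2\delta$. Instead it remains at rest, for times as long as any prescribed power of $1/\e$. The vortex is held by the radiation pressure of a standing sound wave whose amplitude tends to zero uniformly.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the small $\e$ limit of the Dirichlet problem
\begin{equation}
\begin{cases}
iu^\e_t-\Delta u^\e+\e^{-2}(|u^\e|^2-1)u^\e=0 &\text{in }\D\times\R,\\
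u^\e=g \text{ on }\partial\D,\qquad u^\e(\cdot,0)=\phi^\e,
\end{cases}
\tag*{$GLS_\e$}
\end{equation}
where $\D\subset\R^2$ is the unit disc and $|g|=1$. The flow conserves
\[
I^\e[u]=\int_\D \tfrac12|\nabla u|^2+\tfrac1{4\e^2}(|u|^2-1)^2\,dx .
\]

Suppose that the data have $m$ vortices, in the sense that
\begin{equation}\label{jac}
J\phi^\e=\det\nabla\phi^\e\rightharpoonup\pi\sum_{i=1}^m d_i\boldsymbol\delta_{\alpha_i},\qquad d_i=\pm1 .
\end{equation}
Colliander and Jerrard \cite{CJ}, working on the torus, considered two hypotheses on the energy. Under the bound
\begin{equation}\label{bounded}
I^\e[\phi^\e]\le \pi m\log\tfrac1\e+O(1)
\end{equation}
they proved that the vortices persist and travel along Lipschitz paths $a_i(t)$. They identified these paths under the stronger assumption
\begin{equation}\label{prepared}
I^\e[\phi^\e]-m\left(\pi\log\tfrac1\e+\gamma\right)-W(\alpha,d)\le o(1).
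\end{equation}
Here $W$ and $\gamma$ are the renormalized energy and the core constant of Bethuel, Brezis and H\'elein \cite{BBH}, and the left side is called the excess energy. The paths then obey the point vortex law
\begin{equation}\label{law}
\dot a_i=-\tfrac1\pi d_i\,{\mathbb J}\,\nabla_{a_i}W,\qquad {\mathbb J}=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\end{equation}
Lin and Xin \cite{LX} obtained \eqref{law} for the Dirichlet and Neumann problems. Jerrard and Spirn \cite{JSp} made it quantitative, Bethuel, Jerrard and Smets \cite{BJS} treated the plane, and del Pino, Juneman and Musso \cite{DJM} constructed solutions for which the first correction can be computed. In all these works the law is derived for data whose excess energy vanishes in the limit.

For dissipative equations, \eqref{bounded} is enough to obtain the motion law. This was shown for the heat flow by Lin \cite{Lin} and by Jerrard and Soner \cite{JSo}, and for $GLS_\e$ with damping of order $1/|\log\e|$ by Kurzke, Melcher, Moser and Spirn \cite{KMMS}. Without damping, the excess energy can survive as a defect measure in the limit of $\nabla u^\e\otimes\nabla u^\e$. To our knowledge it has remained unknown since \cite{CJ,LX} whether this measure can exert a force on a vortex, that is, whether \eqref{jac} and \eqref{bounded} imply \eqref{law}.

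We prove that for the Dirichlet problem they do not. Take
\begin{equation}\label{g}
g=e^{i(\theta+\delta\sin\theta)},\qquad \delta>0 \text{ small and fixed}.
\end{equation}
For one vortex at $a=(a_1,a_2)$ one has $W(a)=-\pi\log(1-|a|^2)-2\pi\delta a_1+\pi\delta^2/2$. According to \eqref{law}, a vortex placed at the origin leaves with velocity $(0,-2\delta)$. Our main result, Theorem~\ref{T.main}, gives for every $n$ a sequence of solutions with excess energy at most $C\delta$ such that
\[
Ju^\e(t)\rightharpoonup\pi\boldsymbol\delta_0\qquad\text{uniformly for }|t|\le\e^{-n}.
\]

The mechanism is as follows. We put the excess energy into a nearly radial acoustic mode of the disc, with wavelength comparable to $\e$. Its energy density behaves like $1/|x|$, so a fraction $\e$ of its energy lies in the vortex core. Moving the vortex by a distance $\e$ then changes the energy of the mode by order $\e$. This is a force of order one, and it can balance $\nabla W$. The effect is analogous to the acoustic trapping of particles \cite{Go}. Forces due to excited modes have also been studied for abelian Higgs vortices, see \cite{KRW}. In the heat flow, a different interaction between vortices and a background phase occurs when the excess energy is logarithmic \cite{BOS}.

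The acoustic mode oscillates about $\e^{-2}$ times per unit time, and we have no stability estimate over such a span. We therefore construct a time periodic solution up to an error so small that no instability can amplify it.

Section 2 fixes notation and a parametrization of functions near the vortex.

Section 3 studies the scattering of sound by the vortex, and computes how the frequency of the mode depends on the position of the vortex. Other results on the linearized operator appear in \cite{CGP,LSS}; we need only a high frequency analysis, which we give directly.

Section 4 constructs periodic solutions up to an arbitrary power of $\e$, and derives the balance of forces.

Section 5 inverts the linearized periodic problem for a suitable frequency.

Section 6 makes the error exponentially small and proves the main theorem. The last two sections adapt ideas from small divisor theory, namely variation of eigenvalues and separation of singular sites \cite{CW,Bo,BB}, together with the conjugation argument of Combes and Thomas \cite{CT}.

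\section{Notation and identities}

For complex numbers we write $u\cdot v=\operatorname{Re}(u\bar v)$. The symbols $\la\cdot,\cdot\ra$ and $\|\cdot\|$ denote the real $L^2$ product and norm in $x$, averaged over $\tau\in\R/2\pi\Z$ when that variable is present. Also $\jr=(1+r^2)^{1/2}$ and $\nabla_\Psi=\nabla+i\nabla\Psi$. We write $z=\sum z_pe^{ip\tau}=z_0+\tilde z$. Fix a smooth cutoff $\chi(r)\in[0,1]$, equal to $0$ for $r\le1$ and to $1$ for $r\ge2$, and put $\chi_1(r)=\chi(r-1)$.

Let $V=f(r)e^{i\theta}$ be the degree one solution of $\Delta V=(|V|^2-1)V$ in the plane. Then $f'>0$, $1-f^2\sim r^{-2}$, $f'\sim r^{-3}$ and $\partial_r^j(1-f)=O(r^{-2-j})$, see \cite{HH}. Since $V$ is locally minimizing \cite{Mi}, its energy in a disc of radius $R$ is $\pi\log R+\gamma+o(1)$.

Put $L=1/\e$ and $B=\{r<L\}$, and let $I$ be the energy on $B$ with $\e=1$. The function $U(Lx,\omega L^2t)$ solves $GLS_\e$ if $U=g$ on $\partial B$ and
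\[
\cE(U):=i\omega U_\tau-\Delta U+(|U|^2-1)U=0 .
\]
The operator $\cE$ is the gradient of the action $\cA(U)=\frac\omega2\la iU_\tau,U\ra+(I[U])_0$. Throughout we impose the symmetry
\[
U(x_1,-x_2,-\tau)=\overline{U(x_1,x_2,\tau)},
\]
which is respected by $\cE$ and by \eqref{g}. It says that the Fourier coefficients in $(\tau,\theta)$ are real.

From now on $a$ is a small real number. Let $V_a=V(x_1-a,x_2)$, with phase $\theta_a$. Define
\[
U^a=V_ae^{h},\qquad H=h_2+\chi(\theta_a-\theta),\qquad Q=e^{-iH}U^a,
\]
where $h=h_1+ih_2$ is the small harmonic function for which $U^a=g$ on $\partial B$. Then $L^2h_1$ and $L(h_2-\delta x_2/L)$ are smooth functions of $(x/L,a)$, uniformly in $L$, and the second vanishes for $a=0$. For $r\ge2$, $Q$ is a positive multiple of $e^{i\theta}$. Hence
\begin{equation}\label{QH}
|Q-V|+|\nabla(Q-V)|+|\nabla H|+|\Delta H|\le C\big(|a|\jr^{-2}+|\delta|L^{-1}+L^{-2}\big).
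\end{equation}
The $a$-derivatives of these quantities are $O(\jr^{-2})$. Next,
\[
e^{-h}\cE(U^a)=-2\partial_jh\,\partial_jV_a-(\partial_jh\,\partial_jh)V_a+(e^{2h_1}-1)|V_a|^2V_a,
\]
and $\cE(U^a)\cdot iU^a=-\nabla|U^a|^2\cdot\nabla(\theta_a+h_2)$. Therefore
\begin{equation}\label{res0}
|\cE(U^a)|\le CL^{-1}\jr^{-1},\qquad |\cE(U^a)\cdot iU^a|\le CL^{-1}\jr^{-3},
\end{equation}
and the same holds for $a$-derivatives. All of these bounds survive differentiation in $\theta$. Pair the formula for $\cE(U^a)$ with $\partial_aU^a=e^h(-\partial_1V_a+V_a\partial_ah)$. The leading term is $-2\delta L^{-1}\int JV$, and $\int JV=\pi$. This gives the second of the expansions
\begin{equation}\label{I0}
\begin{gathered}
I[U^a]=\pi\log L+\gamma+\tfrac\pi2\delta^2+o(1),\\
\partial_aI[U^a]=-2\pi\delta L^{-1}+O(L^{-2}\log L),
\end{gathered}
\end{equation}
with the error estimate valid in $C^1$ with respect to $a$. The first follows directly from the definition of $U^a$.

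Time independent perturbations of the phase are best treated multiplicatively, as in \cite{DKM}. For $\xi(x,\tau)$ vanishing on $\partial B$ set
\begin{gather*}
\varphi=\varphi[\xi]=\chi_1f^{-2}\,\xi_0\cdot iV,\qquad y=\xi-i\varphi V,\\
q=Q+y,\qquad \Psi=H+\varphi,\qquad \Phi_a(\xi)=e^{i\Psi}q .
\end{gather*}
For $r\ge3$, $y_0$ is a real multiple of $V$. The derivative
\[
D\Phi\,v=e^{i\Psi}\big(v+i\varphi[v](q-V)\big)
\]
is invertible, pointwise in $x$, when $q-V$ is small. Let $G(\xi)=D\Phi^*\cE(\Phi(\xi))$ be the gradient of $\cA\circ\Phi$. Explicitly,
\begin{equation}\label{G}
\begin{gathered}
G=E+\chi_1f^{-2}\big(E\cdot i(q-V)\big)_0\,iV,\\
E=i\omega q_\tau-\nabla_\Psi^2q+(|q|^2-1)q .
\end{gathered}
\end{equation}
Conservation of mass shows that, for $r\ge3$,
\begin{equation}\label{div}
G_0\cdot iV=(E\cdot iq)_0=-\operatorname{div}\Big(|q_0|^2\nabla(\theta+\Psi)+(\nabla_\Psi\tilde y\cdot i\tilde y)_0\Big).
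\end{equation}
With $\phi=\varphi[v]$ and $z=v-i\phi V$, the Hessian of $\cA\circ\Phi$ is the time average
\begin{equation}\label{hess}
\begin{aligned}
\cH(v)=\int_B\Big(&\omega\, iz_\tau\cdot z+|\nabla_\Psi z|^2+(|q|^2-1)|z|^2+2(q\cdot z)^2\\
&+|q|^2|\nabla\phi|^2+2\nabla\phi\cdot(\nabla_\Psi z\cdot iq+\nabla_\Psi q\cdot iz)\Big)_0dx .
\end{aligned}
\end{equation}
We use the same letter for the associated operator.

For time independent $\zeta=y+i\varphi V$ define
\[
\|\zeta\|_{X_s}=\|\nabla\varphi\|+\|y\|_{H^1},\qquad
\|\zeta\|_{Z_s}=\|\nabla\varphi\|_{H^1}+\|y\|_{H^2},
\]
and $\|F\|_{S_s}=\|F\|+\|F\|_{X_s^*}$. Since $\varphi$ is odd in $\theta$, we have $\|\varphi/r\|\le\|\nabla\varphi\|$. Thus $\|\zeta\|_{X_s}^2$ is equivalent to $\int|\nabla\zeta|^2+(1-f^2)|\zeta|^2+(V\cdot\zeta)^2$. Del Pino, Felmer and Kowalczyk \cite{DFK} proved that, among functions on $\R^2$ for which this integral is finite, the form
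\[
\cB(\zeta)=\int|\nabla\zeta|^2-(1-f^2)|\zeta|^2+2(V\cdot\zeta)^2
\]
is nonnegative, with kernel spanned by $\partial_1V$ and $\partial_2V$. Our symmetry excludes $\partial_2V$. Put $\Lambda=(1-\chi)\partial_1V$, and let ${\mathcal L}_V$ be the operator of $\cB$.

\begin{lemma}\label{L.static}
For $\zeta\in H^1_0(B)$ we have $\cB(\zeta)\ge c\|\zeta\|_{X_s}^2-C\la\zeta,\Lambda\ra^2$. The problem ${\mathcal L}_V\zeta=F+c'\Lambda$, $\la\zeta,\Lambda\ra=0$ has a unique solution $(\zeta,c')\in H^1_0\times\R$, and $\|\zeta\|_{Z_s}+|c'|\le C\|F\|_{S_s}$. The constants do not depend on $L$.
\end{lemma}

\begin{proof}
If $\zeta=\alpha e^{i\theta}+i\varphi V$ is supported in $r\ge R\ge3$, then
\[
\cB(\zeta)=\cB(\alpha e^{i\theta})+\int f^2|\nabla\varphi|^2+4f\alpha\nabla\varphi\cdot\nabla\theta ,
\]
which is coercive for large $R$. By a partition of unity, $\cB(\zeta_j)\ge c\|\zeta_j\|_{X_s}^2-o(1)$ whenever $\zeta_j\rightharpoonup0$ in $X_s(\R^2)$. A normalized sequence violating the first claim would therefore converge strongly to a nonzero element of the kernel orthogonal to $\Lambda$. This is impossible. The Lax-Milgram lemma now gives the solution and bounds it in $X_s$. The equation bounds $\|\Delta\zeta\|$, and $\|\nabla^2\zeta\|\le\|\Delta\zeta\|$ because $B$ is convex.
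\end{proof}

We will use the Liouville-Green approximation for Bessel functions \cite[Ch.~6]{Ol}. Let $\vartheta(m,x)=\sqrt{x^2-m^2}-m\arccos(m/x)$. For $x>m\ge0$, as long as the error term is bounded,
\begin{equation}\label{debye}
J_m(x)+iY_m(x)=\sqrt{\tfrac2\pi}\,(x^2-m^2)^{-\frac14}\Big(e^{i(\vartheta(m,x)-\pi/4)}+O\big(x^2(x^2-m^2)^{-\frac32}\big)\Big).
\end{equation}

\section{Scattering and resonance}

The linearization of $E$ at $(q,\Psi)=(Q,H)$ acts on the pair $(z_p,\overline{z_{-p}})$, $p\ge1$, as $K^a_{p\omega}$, where
\[
K^a_\nu=\begin{pmatrix}-\nabla_H^2+2|Q|^2-1&Q^2\\ \bar Q^2&-\nabla_{-H}^2+2|Q|^2-1\end{pmatrix}-\nu\Sigma,
\qquad \Sigma=\diag(1,-1).
\]
Let $K_\nu$ be this operator with $(Q,H)$ replaced by $(V,0)$. A pair lies in \emph{sector} $m$ if its entries have angular frequencies $m$ and $m-2$. Sectors are preserved by $K_\nu$ and by the smooth unitary matrix
\[
T=\begin{pmatrix}\cos\beta&e^{2i\theta}\sin\beta\\-e^{-2i\theta}\sin\beta&\cos\beta\end{pmatrix},\qquad \tan2\beta=f^2/\nu .
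\]
We identify a pair $v$ with $T^*v=(v^o,v^c)$, and call these its open and closed components. In this frame $K_\nu=K^0+\cW$, where
\begin{gather*}
K^0=\diag(-\Delta-k^2,\,-\Delta+k^2+2),\qquad k=k(\nu)=\big(\sqrt{1+\nu^2}-1\big)^{1/2},\\
\cW=-\diag(\rho,\rho_c)+\cW',\qquad \rho=2(1-f^2)+\sqrt{\nu^2+f^4}-\sqrt{\nu^2+1}.
\end{gather*}
Here $\rho_c=O(\jr^{-2})$ and $\cW'=-2T^*\nabla T\cdot\nabla-T^*\Delta T$. We always take $\nu$ large, so that $\nu\approx k^2$. Direct computation gives
\begin{equation}\label{Wp}
|\cW'v|\le C\nu^{-1}\jr^{-2}(|v|+|\partial_rv|+|\partial_\theta v|),
\end{equation}
and the diagonal entries of $\cW'$ carry a further factor $\nu^{-1}$.

Introduce the weights
\[
w=\jr^{-3/2}+L^{-1/2}\jr^{-1/2}\la r/L\ra^{-1},\qquad w_m=w+\frac{|m|/k}{(\jr+|m|/k)^2},
\]
allowing $L=\infty$. Note that $w\ge c/L$ on $B$. On $B$ or on $\R^2$, set
\[
\|v\|_X^2=\sum_m\int w_m\big(|v_m|^2+k^{-2}|\nabla v_m|^2\big),
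\]
where $v_m$ is the part of $v$ in sector $m$. Up to constants this norm is the same in both frames. Using the angular part of the gradient where $r<|m|/k$, we find
\begin{equation}\label{hardy}
\jm\int\jr^{-2}|v_m|^2\le Ck\|v_m\|_X^2 .
\end{equation}
Let ${\mathbf J}_m=J_{|m|}(kr)e^{im\theta}$. Let $\Gamma$ be the real part of the outgoing resolvent of $-\Delta-k^2$ in $\R^2$. At angular frequency $m$ its kernel is $-\frac14J_{|m|}(kr_<)Y_{|m|}(kr_>)e^{im(\theta-\theta')}$.

\begin{lemma}\label{L.res}
For large $k$ the following hold with absolute constants.

(a) $\|\Gamma\|_{X^*\to X}+\|{\mathbf J}_m\|_X^2\le C/k$. The inverse of $-\Delta+k^2+2$, on $\R^2$ or with Dirichlet conditions on $B$, maps $X^*\to X$ with norm at most $C/k^2$.

(b) As maps $X\to X^*$, the operators $\cW$, $\cW'$ and the diagonal part of $\cW'$ have norms at most $C$, $C/k$ and $C/k^3$.

(c) For $v\in H^1_0(B)$, $\|v\|_X\le Ck^{-1}\|K_\nu v\|_{X^*}+CL^{-1/2}\|v\|$.
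\end{lemma}

\begin{proof}
1. The weight $w_m$ is decreasing, $|\nabla w_m|\le Cw_m$, and $w_m(0)+\int_0^\infty w_m\,dr\le C$. The outgoing resolvent $R$ satisfies the Agmon-H\"ormander estimate \cite{AH}
\[
\sup_{s\ge1}s^{-1/2}\|RF\|_{L^2(r<s)}\le Ck^{-1}\sum_{j\ge0}2^{j/2}\|F\|_{L^2(2^j\le\jr<2^{j+1})} .
\]
So $R$ maps $L^2(w_m^{-1})$ to $L^2(w_m)$ with norm at most $C/k$. Let $R_e=(-\Delta+k^2)^{-1}$. Weighted energy estimates show that $R_e$ maps $X^*$ to $X\cap L^2(w_m^{-1})$ with norm at most $C/k^2$. By duality it maps $L^2(w_m)$ to $X$ with the same bound. The identity $R=R_e+2k^2R_e^2+4k^4R_eRR_e$ gives $\|R\|_{X^*\to X}\le C/k$. Since $\operatorname{Im}R=\frac14{\mathbf J}_m\otimes{\mathbf J}_m$ at frequency $m$, the first part of (a) follows. The second part is the usual energy estimate. Part (b) follows from \eqref{Wp} and \eqref{hardy}.

2. For (c), apply (a) to $(1-\chi(4r/L))v$. The commutator has $X^*$ norm at most $CL^{-1/2}\|v\|_{H^1}$, and $w_m\le C/L$ for $r\ge L/4$. Hence
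\[
\|v\|_X\le Ck^{-1}(\|K_\nu v\|_{X^*}+\|v\|_X)+CL^{-1/2}(\|v\|+k^{-1}\|\nabla v\|).
\]
Now use $\|\nabla v\|^2\le Ck^2\|v\|^2+C\|K_\nu v\|_{X^*}\|v\|_X$ and absorb.
\end{proof}

Let ${\mathcal G}=\diag(\Gamma,(-\Delta+k^2+2)^{-1})$ on $\R^2$, with $L=\infty$ in the weights. Then $\psi_m=(1+{\mathcal G}\cW)^{-1}({\mathbf J}_m,0)$ solves $K_\nu\psi_m=0$. The integral equation gives, as $r\to\infty$,
\begin{equation}\label{asym}
\psi_m^o=\big(J_{|m|}(kr)-t_mY_{|m|}(kr)\big)e^{im\theta}+o(r^{-1/2}),\qquad \psi_m^c=o(r^{-1/2}),
\end{equation}
locally uniformly in $\nu$. Here $t_m=-\frac14\la(\cW\psi_m)^o,{\mathbf J}_m\ra=O(1/k)$ is continuous in $\nu$. The phase shift is $\eta_m=\arctan t_m$. The next result separates sector $0$ from all the others.

\begin{proposition}\label{P.shift}
For large $k$ and all $m\ne0$, $\eta_0-\eta_m\ge ck^{-3}$.
\end{proposition}

\begin{proof}
1. Eliminate the closed component. By Lemma~\ref{L.res}, the resulting perturbation of $-\Delta-k^2$ is $-\rho+O(k^{-3})$ as a map $X\to X^*$. So $t_m=s_{|m|}+O(k^{-4})$ uniformly in $m$, where $s_m$ is defined in the same way for the scalar operator $-\Delta-k^2-\rho$. Let $u_m(r)$, $m\ge0$, be the radial parts of the corresponding solutions. It suffices to show that $s_m$ decreases in $m$ and that $s_0-s_1\ge ck^{-3}$.

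2. We compare consecutive phase shifts, as in Tietz's formula from potential scattering. Apply $\partial_1+i\partial_2$ to the equation for $u_me^{im\theta}$. This shows that $\hat u=-k^{-1}(u_m'-mu_m/r)$ solves the equation of order $m+1$ with source $-k^{-1}\rho'u_m$. At infinity $\hat u$ behaves like $J_{m+1}-s_mY_{m+1}$. Consequently
\[
\hat u-u_{m+1}=-k^{-1}(1-\Gamma\rho)^{-1}\Gamma(\rho'u_m),
\]
and the Wronskian of $\hat u$ and $u_{m+1}$ gives $\frac2\pi(s_m-s_{m+1})=-k^{-1}\int\rho'u_mu_{m+1}\,r\,dr$. Replace $u_{m+1}$ by $\hat u$, integrate by parts, and estimate the error by Lemma~\ref{L.res}(a). The result is
\[
\tfrac2\pi(s_m-s_{m+1})=k^{-2}\int_0^\infty\Big(-\frac{m\rho'}r-\frac12\Delta\rho+O(k^{-1}\jr^{-9/2})\Big)u_m^2\,r\,dr .
\]
We have $-\rho'/r\ge c\jr^{-4}$ and $|\Delta\rho|\le C\jr^{-4}$. So the right side is positive once $m$ exceeds an absolute constant.

3. For each of the remaining $m$, let $k\to\infty$. Then $u_m=J_m(kr)+O(k^{-3/2})$ in $X$, and $krJ_m(kr)^2$ tends weakly and boundedly to $1/\pi$. Since $\int_0^\infty\rho''dr=0$,
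\[
k^3(s_m-s_{m+1})\to\frac{2m+1}4\int_0^\infty\frac{2(f^2)'}r\,dr>0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{L.cavity}
Let $\nu$ range over a compact set of large frequencies, and let $|m|\le L^{1/10}$. There is a solution $\psi_m^L$ of $K_\nu\psi=0$ in $B$, with $\|\psi^L_m\|_X\le Ck^{-1/2}$, having the following property. The solutions of $K_\nu v=F$ in sector $m$ with $v^c=0$ on $\partial B$ are $v=\alpha\psi_m^L+v_F$, $\alpha\in\R$, where $\|v_F\|_X\le Ck^{-1}\|F\|_{X^*}$. Uniformly as $L\to\infty$,
\[
\sqrt{\tfrac{\pi kL}2}\,v^o(L)=\alpha\left(\frac{\cos(kL-\frac{|m|\pi}2-\frac\pi4+\eta_m)}{\cos\eta_m}+o(1)\right)+O\big(k^{-1/2}\|F\|_{X^*}\big).
\]
\end{lemma}

\begin{proof}
Let ${\mathcal G}_L$ consist of the restriction of $\Gamma$ to $B$ and the Dirichlet inverse of $-\Delta+k^2+2$. Put $\psi_m^L=(1+{\mathcal G}_L\cW)^{-1}({\mathbf J}_m,0)$ and $v_F=(1+{\mathcal G}_L\cW)^{-1}{\mathcal G}_LF$. At $r=L$ their open components equal $J_{|m|}(kL)-t_m^LY_{|m|}(kL)$ and $O(k^{-1/2}\|F\|_{X^*})Y_{|m|}(kL)$, with $t^L_m$ defined like $t_m$.

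In the norms with $L=\infty$, the part of $\cW\psi_m$ in $r>L$ is $O(\jm L^{-1/2})$ in $X^*$. The weighted energy estimate shows that the $H^1$ norm of $\psi_m^c$ on $L-1<r<L$ is $O(\jm L^{-3/4})$. So $\psi_m$ solves the integral equation for $\psi_m^L$ up to $o(1)$, and $t_m^L=t_m+o(1)$. Now use \eqref{debye}.
\end{proof}

We can now fix the parameters. The function $k(\nu)$ extends analytically across $\nu=0$ and is not a polynomial. A finite relation $\sum n_pk(p\omega)\equiv0$ would thus give $\sum n_pp^j=0$ for infinitely many $j$, so that all $n_p$ vanish. We may therefore fix a large $\omega_*$ for which the numbers $k_p=k(p\omega_*)$, $p\ge1$, are rationally independent. From here on $\eta_m$ refers to $\nu=\omega_*$. By Proposition~\ref{P.shift},
\[
\kappa:=\frac{k_1^2}{4k'(\omega_*)}\big(\tan(\eta_0-\eta_1)+\tan(\eta_0-\eta_{-1})\big)>0 .
\]
We consider frequencies $\omega=\omega_*+\sigma/L$ with $\sigma$ near $\sigma_*=\kappa a_*^2$. The remaining parameters are chosen in this order: $a_*>0$ small, $P_1$ large, $\delta$ small, $P$ large, and finally $L$. Constants $C,c$ may now depend on $\omega_*$, and constants $C_*$ also on $a_*$. Neither kind depends on the later parameters. The symbol $o(1)$ refers to $L\to\infty$.

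By Kronecker's theorem we may let $L\to\infty$ along a sequence on which, modulo $\pi$,
\begin{equation}\label{kron}
k_1L-\tfrac\pi4+\eta_0\to\tfrac\pi2,\qquad k_pL+pk'(p\omega_*)\sigma_*\to0\quad(2\le p\le P).
\end{equation}
Since $t_0^L$ is continuous in $L$, we may change $L$ by $o(1)$ so that $\psi_0^L$ vanishes on $\partial B$ when $\nu=\omega_*$. Only such $L$ are used below.

Let $M=L^\mu$, and let $\Pi$ project onto the sectors $|m|\le M$. We write $A_1\les A_2$ if $A_1\le C(P,\delta)M^{C}A_2$ with an \emph{absolute} exponent. Finitely many such exponents occur. We fix the absolute constant $\mu\le1/10$ so small that every such factor is $o(L^{1/10})$. A quantity is \emph{negligible} if it is $O(L^{-N_0})$, where $N_0\to\infty$ as $P\to\infty$. For any norm, put
\[
\|v\|_{X,\varrho}=\sum_m\varrho(m)\|v_m\|_X,\qquad \varrho(m)=(1+|m|)^{s_0}(1+|m|/m_0)^P .
\]
Here $s_0$ is a large absolute constant and $m_0=m_0(P)$ is large. The weight $\varrho$ is submultiplicative.

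The nonlinear terms require two more norms. In one sector, with $\nu=p\omega_*$, set
\begin{gather*}
\|v\|_Z=\|\jr^{1/2}v^o\|_\infty+\|(\Delta+k^2)v^o\|+\|v^c\|_{H^2},\\
\|F\|_S=\|F\|+\sup_{\pm,\,R\le L}\Big|\int_0^Re^{\pm ikr}F^o(r)\,r^{1/2}dr\Big| .
\end{gather*}

\begin{lemma}\label{L.Z}
Let $|m|\le M$, and let $\lesssim$ allow a factor $C(p)\jm^C$ with absolute exponent.

(a) If $v=0$ on $\partial B$, then
\[
\|v\|_X+\|\jr^{1/2}v\|_\infty+\|r^{1/2}\nabla v\|_{L^\infty(r\ge1)}\lesssim\|v\|_Z\lesssim\|v\|_X+\|K^0v\|_S .
\]

(b) $\|F\|_S+\|F\|_{X^*}\le C\|w^{-1/2}F\|$. For every $F$ there is $v_1$, vanishing on $\partial B$, with $\|v_1\|_X+\|w^{-1/2}(K^0v_1-F)\|\lesssim\|F\|_S$.
\end{lemma}

\begin{proof}
Closed components are handled by $H^2$ estimates and the radial Sobolev inequality. In $r\le R_m+1$, where $R_m=\jm^2$, we use interior elliptic estimates. For $r\ge1$ let $u=r^{1/2}v^o(r)$ and $A_\pm=e^{\mp ikr}(u'\pm iku)$. If $K^0v=F$, then
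\begin{equation}\label{Apm}
A_\pm'=e^{\mp ikr}\big((m^2-\tfrac14)r^{-2}u-r^{1/2}F^o\big).
\end{equation}
On unit intervals the equation bounds $u'$ in terms of $\sup|u|$ and $\|F\|$. This gives the first inequality of (a). Gronwall's inequality on $r\ge R_m$ gives the second.

The first part of (b) is the Cauchy-Schwarz inequality. For the second, discard the part of $F^o$ in $r<R_m$, and solve \eqref{Apm} with $A_\pm(R_m)=0$. Then $|A_\pm|\lesssim\|F\|_S$. Subtract $u(L)\chi(4r/L)\cos k(r-L)$ from $u$ to meet the boundary condition. This creates an error $\lesssim L^{-3/2}\|F\|_S$ supported in $r\ge L/4$, which is acceptable.
\end{proof}

\begin{proposition}\label{P.mode}
Let $|a|$ and $|\delta|$ be smaller than a constant independent of $P$, and let $L$ be large. All functions below lie in the range of $\Pi$, and all solutions vanish on $\partial B$.

(i) There are $\sigma_0(a,\delta)$ and $\psi(a,\delta)$ such that, with $\omega_0=\omega_*+\sigma_0/L$,
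\[
\Pi K^a_{\omega_0}\psi=0,\qquad \la\Sigma\psi,\psi\ra=L,
\]
\[
|\sigma_0|+\|\psi\|_{X,\varrho}+\|\jr^{1/2}\psi\|_\infty+\|r^{1/2}\nabla\psi\|_{L^\infty(r\ge1)}\le C,\qquad \|\psi\|_{Z,\varrho}\les1 .
\]
Derivatives in $(a,\delta)$ up to order three obey the same bounds.

(ii) The problem $\Pi K^a_{\omega_0}v=F+\varsigma L^{-1}\Sigma\psi$, $\la v,\Sigma\psi_0^L\ra=0$ is uniquely solvable for $(v,\varsigma)$, and $\|v\|_{Z,\varrho}+|\varsigma|\les\|F\|_{S,\varrho}$.

(iii) There is $c_P>0$ such that, if $|\sigma_0-\sigma_*|\le2c_P$ and $2\le p\le P$, then $\Pi K^a_{p\omega_0}v=F$ is uniquely solvable and $\|v\|_{Z,\varrho}\les\|F\|_{S,\varrho}$.

(iv) $\sigma_0=\kappa a^2+O(|a|^3+|\delta|)+o(1)$ and $\partial_a\sigma_0=2\kappa a+O(a^2+|\delta|)+o(1)$.
\end{proposition}

\begin{proof}
1. By \eqref{QH}, $K^a_\nu-K_\nu$ is a first order operator, and the $j$-th angular components of its coefficients are bounded by $C_l\la j\ra^{-l}(|a|+|\delta|+L^{-1})w$ for every $l$. So its norm from $(X,\varrho)$ to $(X^*,\varrho)$ is at most $Ck(|a|+|\delta|+L^{-1})$. By dominated convergence, $C$ is independent of $P$ once $m_0$ is large. Derivatives in $(a,\delta)$ are bounded in the same way, as is $L^{-1}\Sigma$.

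For $2\le p\le P$ and small $c_P$, \eqref{kron} shows that the cosine in Lemma~\ref{L.cavity} has modulus at least $1/2$. Hence $\|K_{p\omega_0}^{-1}\|_{X^*\to X}\le C/k$ in each sector. A Neumann series gives (iii) in the norms $(X,\varrho)$ and $(X^*,\varrho)$.

2. Let $\nu=\omega_*$. For $m\ne0$ the cosine has modulus at least $c$, by \eqref{kron} and Proposition~\ref{P.shift}. In sector $0$ the kernel is spanned by $\psi_0^L$. This function has the asymptotics \eqref{asym}, so $L^{-1}\la\Sigma\psi_0^L,\psi_0^L\ra\ge c$. Given $F$, choose $\varsigma$ so that $F+\varsigma L^{-1}\Sigma\psi_0^L$ is orthogonal to $\psi_0^L$. The Dirichlet problem is then solvable, and Lemma~\ref{L.cavity} bounds the solution modulo $\psi_0^L$. So the radial version of (ii) is uniformly invertible from $X^*$ to $X\times\R$. The implicit function theorem now gives (i) and (ii) in the norms $(X,\varrho)$ and $(X^*,\varrho)$.

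3. The operator $K^a_{p\omega_0}-K^0$, with $K^0$ taken at $p\omega_*$, is of first order with coefficients $O(\jm w)$. Given $F$ bounded in $S$, subtract the function $v_1$ of Lemma~\ref{L.Z}(b) and apply Steps 1 and 2 to bound $v$ in $X$. The equation then bounds $K^0v$ in $S$, and Lemma~\ref{L.Z}(a) bounds $v$ in $Z$. The same argument applies to $\psi$ and its derivatives. In their pointwise bounds, the powers of $\jm$ are absorbed by $(1+|m|)^{s_0}$.

4. It remains to prove (iv). Take $\delta=0$ and let $s(\theta)=L^{1/2}\partial_r\psi^o(L,\theta)$, with Fourier coefficients $\hat s_j$. Then $|\hat s_0|\ge c$, and $s-\hat s_0=O(a)$ by (i). Put $\ell=k'(\omega_*)\sigma_0=O(a)+o(1)$.

For $m=0,\pm1$ take $\psi_m$ at frequency $\omega_0$, translate it by $(a,0)$, and apply the change of gauge $\chi(\theta_a-\theta)$. The result is annihilated by $K^a_{\omega_0}$, up to coefficients of size $L^{-2}$. Also $(1-\Pi)K^a_{\omega_0}\psi=o(1)$ in $X^*$. Apply Green's formula to these two approximate solutions. On $\partial B$, the distance to $(a,0)$ is $L-a\cos\theta+o(1)$. So \eqref{asym} and \eqref{kron} give
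\begin{gather*}
\int\sin(\ell-k_1a\cos\theta)\,s\,d\theta=o(1),\\
\int\cos(\eta_{\pm1}-\eta_0+\ell-k_1a\cos\theta)\,e^{\mp i\theta}s\,d\theta=o(1).
\end{gather*}
Expanding in $a$, these become
\begin{gather*}
\ell\hat s_0=\tfrac12k_1a(\hat s_1+\hat s_{-1})+O(a^3)+o(1),\\
\hat s_{\pm1}=\tfrac12k_1a\tan(\eta_0-\eta_{\pm1})\hat s_0+O(a^2)+o(1).
\end{gather*}
Hence $\sigma_0(a,0)=\kappa a^2+O(a^3)+o(1)$. The rest of (iv) follows from the uniform $C^3$ bounds.
\end{proof}

\section{Approximate solutions and force balance}

We extend $\Pi$ to functions of $(x,\tau)$. It keeps the time average and the sectors $|m|\le M$ of the harmonics $1\le p\le P$. On its range put
\[
\|\xi\|_{\mathbf Z}=\|\xi_0\|_{Z_s,\varrho}+\sum_{p=1}^PM^p\|(\xi_p,\overline{\xi_{-p}})\|_{Z,\varrho},
\]
and define $\|\cdot\|_{\mathbf S}$ in the same way from $S_s$ and $S$. For time independent functions, sector $m\ge1$ consists of the frequencies $m$ and $2-m$. Let $\hat\psi$ be the function whose only nonzero harmonics are $(\hat\psi_1,\overline{\hat\psi_{-1}})=\psi$.

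\begin{theorem}\label{T.approx}
Let $a_*$ be small, let $\delta>0$ be small depending on $a_*$, and let $P$ and $L$ be large. For $|\sigma-\sigma_*|\le c_P$ and $\omega=\omega_*+\sigma/L$, there are $a$, $b>0$ and
\[
\xi=bL^{-1/2}\hat\psi+\xi'=\Pi\xi,
\]
of class $C^1$ in $\sigma$, such that $U=\Phi_a(\xi)$ has the following properties.

(i) $a_*/2\le a\le2a_*$, $b^2=4\pi\delta/\partial_a\sigma_0+o(1)$, $|\partial_\sigma a|\le C_*$, $|\partial_\sigma b|\le C_*b$, and $\|\xi'\|_{\mathbf Z}+\|\partial_\sigma\xi'\|_{\mathbf Z}\les L^{-1}$.

(ii) $\|\cE(U)\|$ is negligible.

(iii) The time average of $I[U]$ is $I[U^a]+\frac12\omega_*b^2+o(1)$.

(iv) There is $C_1=C_1(P_1)$ with the following property, for $P$ large depending on $P_1$. Let $F=\Lambda$, or let $\|F\|=1$ with $F$ containing only harmonics $1\le p\le P_1$ and sectors $|m|\le P_1$. Then there is $v_F$, vanishing on $\partial B$ and of degree at most $P$ in $\tau$, with $\|v_F\|\le L^{C_1}$ and $\|\cH v_F-F\|\le L^{-11}$.
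\end{theorem}

\begin{proof}
Write $\Pi G(\xi)=G(0)+{\mathcal L}\xi+{\mathcal R}(\xi)$ at frequency $\omega_0$. Here ${\mathcal R}$ is a polynomial whose terms have degrees two to four.

1. {\bf Claim:} The multilinear forms in ${\mathcal R}$ have norm $\les1$ from ${\mathbf Z}$ to ${\mathbf S}$.

The weights are submultiplicative and the coefficients are smooth in $\theta$. So we may take each factor in one harmonic and one sector, with norm one. By Lemma~\ref{L.Z} and the radial Sobolev inequality, $y$ and $\nabla\varphi$ are $\les\jr^{-1/2}$, and so is $\nabla y$ for $r\ge1$. Each monomial in \eqref{G} contains at most one other factor, and that factor is the sum of an $L^2$ function and a function $\les\jr^{-1/2}$. Since $\|\jr^{-1}\|\les1$, all nonlinear terms are $\les1$ in $L^2$. The same holds for the nonlinear terms of the current in \eqref{div}. Integrating by parts against $\varphi$, we obtain the $X_s^*$ bound for the time average.

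It remains to bound the oscillatory integral in the $S$ norm. It can be estimated absolutely, with a logarithmic loss, for cubic terms, for terms containing a time independent factor or a closed component, and for terms with a coefficient $O(\jr^{-2})$. Now $Q$ and the entries of $T$ are constant multiples of $e^{ij\theta}$, up to $O(\jr^{-2})$. So we are left with the product of two open components on $r\ge1$, from harmonics $p$ and $p'$, contributing to the harmonic $p''=|p\pm p'|\ge1$. In the notation of \eqref{Apm}, the integral is a combination of terms
\[
\int_1^Re^{i(\pm k_p\pm k_{p'}\pm k_{p''})r}A(r)\hat A(r)\,r^{-1/2}dr,
\]
where both amplitudes satisfy $\sup|A|+\int_1^L r^{-1/2}|A'|\,dr\les1$. The function $k(\nu)$ increases and $k(\nu)/\nu$ decreases strictly. Hence $k_p,k_{p'},k_{p''}$ satisfy strict triangle inequalities, and the exponent is never zero. One integration by parts proves the claim.

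2. The operator ${\mathcal L}$ acts on harmonic $p$ as $\Pi K^a_{p\omega_0}$. On time averages it differs from ${\mathcal L}_V$ by an operator of norm $O(|a|+\delta+L^{-1})$ from $(Z_s,\varrho)$ to $(S_s,\varrho)$. To see this, use \eqref{QH}, \eqref{res0} and \eqref{G} for the $L^2$ norm. For the $X_s^*$ norm use \eqref{div}, in which the linearized currents differ by
\[
(|Q|^2-f^2)\nabla\varphi+2(y_0\cdot Q)\nabla H+2\big(y_0\cdot(Q-V)\big)\nabla\theta .
\]
So Lemma~\ref{L.static} remains valid for this operator. Also $\|G(0)\|_{\mathbf S}\les L^{-1}$, by \eqref{res0} and $\|\varphi/r\|\le\|\nabla\varphi\|$.

3. Fix $a$ with $|\sigma_0-\sigma_*|\le2c_P$, and $b$ in a compact subset of $(0,\infty)$. At frequency $\omega=\omega_0+\sigma'/L$ we solve
\begin{equation}\label{LS}
\Pi G(\xi)=c'\Lambda,\qquad \la\xi',\Lambda\ra=0,\qquad \la(\xi'_1,\overline{\xi'_{-1}}),\Sigma\psi_0^L\ra=0
\end{equation}
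for $\xi'$, $c'$ and $\varsigma=\sigma'bL^{-1/2}$. The first equation reads
\[
{\mathcal L}\xi'+i\varsigma L^{-1}\hat\psi_\tau-c'\Lambda=-G(0)-{\mathcal R}(\xi)-ib^{-1}L^{1/2}\varsigma\,L^{-1}\xi'_\tau .
\]
By Step 2 and Proposition~\ref{P.mode}, the left side has an inverse of norm $\les1$. By Lemma~\ref{L.Z}, $\|L^{-1}\xi'_\tau\|_{\mathbf S}\les\|\xi'\|_{\mathbf Z}$. So on the ball of radius $L^{-3/4}$ the right side has norm $\les L^{-1}$ and Lipschitz constant $\les L^{-1/4}$. The contraction principle gives a solution with
\[
\|\xi'\|_{\mathbf Z}+|c'|\les L^{-1},\qquad |\sigma'|\les L^{-1/2}.
\]
The weighted $L^2$ estimates of Step 1 also apply to the discarded harmonics and sectors. There the weight is at least $c(P)M^P$, so $(1-\Pi)G(\xi)$ is negligible. Differentiating the fixed point equation shows that all these estimates hold for first derivatives in $(a,b)$ as well.

4. We compute $c'$. Since $\chi_1\Lambda=0$, we have $e^{-i\Psi}\cE(U)=c'\Lambda$ up to a negligible term. Let $\partial_a\cA$ be the derivative of $\cA(\Phi_a(\xi))$ at fixed $\xi$ and $\omega$. Up to a negligible term,
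\[
\partial_a\cA=c'\la\Lambda,\partial_aQ+iq\,\partial_aH\ra=c'\big(-\la\Lambda,\partial_1V\ra+O(a)+o(1)\big).
\]
On the other hand, $\partial_a\cA$ is the integral of a polynomial in $(y,\nabla y,\nabla\varphi)$ with coefficients $O(\jr^{-2})$. Its constant term is given by \eqref{I0}. Its linear term is $\la\partial_aG(0),\xi_0\ra\les L^{-2}$. Differentiating $\Pi K^a_{\omega_0}\psi=0$ in $a$ and pairing with $\psi$, we see that the term quadratic in $\hat\psi$ is
\[
\tfrac12b^2L^{-1}\la(\partial_aK^a)\psi,\psi\ra=\tfrac12b^2L^{-1}\partial_a\sigma_0 .
\]
All other terms are $\les L^{-3/2}$. Thus $c'=0$ and $\omega=\omega_*+\sigma/L$ hold exactly when
\begin{equation}\label{balance}
\tfrac12b^2\,\partial_a\sigma_0(a,\delta)=2\pi\delta+o(1),\qquad \sigma_0(a,\delta)=\sigma+o(1),
\end{equation}
with errors that are small in $C^1$ as functions of $(a,b)$. By Proposition~\ref{P.mode}(iv), $\partial_a\sigma_0$ is comparable to $a_*$ on $[a_*/2,2a_*]$, and $\sigma_*$ is an interior value of $\sigma_0$ there. The implicit function theorem solves \eqref{balance}, and gives (i) and (ii).

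5. Expand $\cA(U)$ in the same way. The linear term is $\les L^{-2}$, and the term quadratic in $\hat\psi$ is $-b^2\sigma'/2L$. The function $bL^{-1/2}\hat\psi$ is bounded in $H^1$, the rest of $y$ is $o(1)$ in $H^1$, and $\|y\|_\infty+\|\nabla\varphi\|=o(1)$. Hence $\cA(U)=I[U^a]+o(1)$. Since $\la iU_\tau,U\ra=-b^2+o(1)$, (iii) follows.

6. For (iv), add $tF$ to the right side of the first equation in \eqref{LS}, and repeat Steps 3 and 4 at the same $\sigma$. Let $C'=P_1+10$. Since $\|F\|_{\mathbf S}\le C(P)LM^{P_1}$, the construction works for $|t|\le L^{-2C'}$, and $(a,b,\xi)$ is Lipschitz in $t$ with constant $L^{C'}$. We obtain $U^t$ with $\|U^t-U\|_\infty\le |t|L^{C'+1}$, and with $\cE(U^t)=t(D\Phi_t^*)^{-1}F$ up to a negligible term. Take $t=L^{-2C'-20}$ and $v_F=t^{-1}D\Phi^{-1}(U^t-U)$. By the chain rule and (ii),
\begin{equation}\label{chain}
\cH=D\Phi^*\,\cE'(U)\,D\Phi+(\text{a negligible operator from }H^2\text{ to }L^2).
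\end{equation}
Taylor expansion of the cubic term in $\cE$ now gives (iv).
\end{proof}

\begin{remark}
The first equation in \eqref{balance} is the balance of forces. Its left side is the radiation pressure, and its right side is $-\partial_{a_1}W(0)$.
\end{remark}

\section{Small divisors}

The sectors and harmonics discarded above contain many near resonances. We avoid them by choosing $\sigma$. Let $\Pi_N$ be the projection onto $|p|\le N$, with no restriction on $m$, and let $A_N=\Pi_N\cE'(U)\Pi_N$ with Dirichlet conditions.

\begin{theorem}\label{T.inverse}
Let $a_*$ and then $\delta$ be small. There is $C_2$, depending only on $\omega_*$ and $a_*$, with the following property. If $N\ge L$ is a fixed power of $L$, and $P$ and then $L$ are large, there is $\sigma$ with $|\sigma-\sigma_*|\le c_P$ such that
\[
\|A_N^{-1}\|_{L^2\to L^2}\le N^2L^{C_2+1}.
\]
\end{theorem}

\begin{proof}
Let $\cH_N=\Pi_N\cH\Pi_N$ and $C_2=C_1+20$. The number $P_1$ is fixed in Step 4. The main point is the following.

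{\bf Claim:} If $\cH_Nv=\lambda v$, $\|v\|=1$ and $|\lambda|\le L^{-C_2}$, then $(\partial_\sigma\cH)(v)\le-L^{-3}$.

1. Let $\phi$ and $z$ be as in \eqref{hess}, and let ${\mathbf v}_p=(z_p,\overline{z_{-p}})$. With the $X$ norm taken at frequency $p\omega$, put
\[
x_p=\|{\mathbf v}_p\|_X,\quad x_s=\|v_0\|_{X_s},\quad \cX^2=\sum_{p\ge1}px_p^2,\quad \cN=\sum_{p\ge1}p\|{\mathbf v}_p\|^2,
\]
and $x_0=0$. Pair the equation with the functions $v_F$ of Theorem~\ref{T.approx}(iv). This gives
\begin{equation}\label{low}
|\la v_0,\Lambda\ra|\le L^{-10},\qquad \sum_{p\le P_1}\sum_{|m|\le P_1}\|({\mathbf v}_p)_m\|^2\le L^{-20}.
\end{equation}

2. Theorem~\ref{T.approx}(i) and Proposition~\ref{P.mode}(i) give
\[
|q_0-V|+|\nabla\Psi|\le C(a+\delta)w,\qquad |\tilde y|\le CbL^{-1/2}\jr^{-1/2}\le Cbw .
\]
The same bounds hold for $\nabla(q_0-V)$ and $\nabla\tilde y$ on $r\ge2$, where $\phi$ is supported. The part of $\tilde y$ that comes from $\xi'$ is $o(w)$, and $|\tilde y|^2=o(w)$.

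Compare $\cH$ with $\cB(v_0)+\sum\la K_{p\omega}{\mathbf v}_p,{\mathbf v}_p\ra$, as bilinear forms. On time averages the difference has norm at most $C(a+\delta)$ in $X_s$. Terms that couple the average to a harmonic contain $\tilde y$ or $\nabla\tilde y$. They involve only $p\le2P$ and have norm $o(1)$ on $X_s\times X$. Distinct harmonics are coupled only through $\tilde y$. Hence Lemma~\ref{L.res}(c) yields
\begin{align*}
k_px_p\le{}&C(a+\delta)k_px_p+Cb(x_{p-1}+x_{p+1})+Ck_pL^{-1/2}\|{\mathbf v}_p\|\\
&+o(1)\Big(x_s1_{p\le2P}+\sum_{|p'-p|\le2P}x_{p'}\Big).
\end{align*}
Since $k_p^2\approx p\omega_*$ and $b^2\le C_*\delta$, we may square, sum and absorb. We get $\cX^2\le C\cN/L+o(1)x_s^2$.

Next test the equation with $v_0$. Lemma~\ref{L.static} and \eqref{low} give $x_s^2\le o(1)\cX^2+CL^{-10}$. Moreover $1=\|v\|^2\le CL^2x_s^2+\cN$. Together these inequalities imply
\begin{equation}\label{XN}
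\cN\ge L^{-1},\qquad \cX^2\le C\cN/L,\qquad x_s^2=o(\cN/L).
\end{equation}

3. Test the equation with $\sum_{p\ge1}z_{-p}e^{-ip\tau}$. On these harmonics the first two terms of \eqref{hess} are both positive. So $\omega\sum p\|z_{-p}\|^2\le C(\cN+x_s^2)$, with an absolute constant. As $\omega_*$ is large,
\[
\la iz_\tau,z\ra=-\sum_{p\ge1}p\big(\|z_p\|^2-\|z_{-p}\|^2\big)\le-\cN/2 .
\]

4. Differentiate \eqref{hess} in $\sigma$ at fixed $v$. The factor $\omega$ contributes $L^{-1}\la iz_\tau,z\ra\le-\cN/2L$. For the other terms we use
\[
|\partial_\sigma q_0|+|\partial_\sigma\nabla\Psi|\le C_*\jr^{-2}+o(w),\qquad |\partial_\sigma\tilde y|\le C_*bw,
\]
with the same bounds for $\nabla\partial_\sigma q_0$ and $\nabla\partial_\sigma\tilde y$ on $r\ge2$. The terms that involve $z_0$ or $\phi$ are at most $C(P)(x_s^2+x_s\cX)=o(\cN/L)$. The rest are bounded by
\[
(C_*b+o(1))\cX^2+C_*\sum_{p\ge1}k_px_p\|\jr^{-1}{\mathbf v}_p\| .
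\]
For $p>P_1$ use $\|\jr^{-1}{\mathbf v}_p\|\le Cx_p$ and $k_p\le CP_1^{-1/2}p$. For $p\le P_1$, \eqref{hardy} and \eqref{low} give $\|\jr^{-1}{\mathbf v}_p\|\le C(k_p/P_1)^{1/2}x_p+L^{-10}$. By \eqref{XN},
\[
(\partial_\sigma\cH)(v)\le\Big(-\frac12+C_*\big(b+P_1^{-1/2}\big)+o(1)\Big)\frac{\cN}L .
\]
Choosing $P_1$ large and $\delta$ small proves the claim.

5. By \eqref{hess}, $\cH_N(v)\ge\frac14\|\nabla v\|^2-CN\|v\|^2$. So at most $CN^2L^2$ of the ordered eigenvalues $\lambda_j(\sigma)$ ever fall below $1$. Each is Lipschitz in $\sigma$. By the claim and first order perturbation theory, its derivative is at most $-L^{-3}$ while $|\lambda_j|\le L^{-C_2}$. Therefore the set of $\sigma$ for which some $|\lambda_j|\le N^{-2}L^{-C_2}$ has measure at most $CL^{5-C_2}<c_P$. Choose $\sigma$ outside this set.

Finally, $D\Phi$ is boundedly invertible on the range of $\Pi_N$, and $\|v\|_{H^2}\le C(\|A_Nv\|+N\|v\|)$. For large $P$, \eqref{chain} transfers the bound from $\cH_N$ to $A_N$.
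\end{proof}

\section{Vortex dynamics}

We can now state and prove the main result.

\begin{theorem}\label{T.main}
There are constants $\delta_0,C>0$ with the following property. Let $0<\delta<\delta_0$, let $g$ be given by \eqref{g}, and let $n\ge1$. Then there are a sequence $\e\to0$, numbers $a_\e\in(0,1)$, and solutions $u^\e\in C([-\e^{-n},\e^{-n}];H^2(\D))$ of $GLS_\e$ such that:

(i) $C^{-1}\delta\le I^\e[u^\e]-\pi\log\frac1\e-\gamma-W(0)\le C\delta$.

(ii) For all $x\in\D$ and $|t|\le\e^{-n}$,
\[
\Big|u^\e(x,t)-V\Big(\frac{x_1}\e-a_\e,\frac{x_2}\e\Big)e^{i\delta x_2}\Big|\le C\e^{1/2}.
\]

(iii) $Ju^\e(t)\to\pi\boldsymbol\delta_0$ in $C^1(\overline\D)^*$, uniformly for $|t|\le\e^{-n}$.

In particular the data satisfy \eqref{jac} and \eqref{bounded}, and the limiting vortex path does not satisfy \eqref{law} on any time interval.
\end{theorem}

\begin{remark}
By \eqref{I0}, the data $U^{a_\e}(x/\e)$ satisfy \eqref{prepared}. By \cite{LX}, their vortex follows \eqref{law}, along a closed orbit of diameter about $2\delta$. These data are uniformly within $C\e^{1/2}$ of ours. So under \eqref{bounded}, the limiting motion is not determined by the initial vortex positions.
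\end{remark}

\begin{remark}
The construction uses the fact that the circle reflects outgoing sound back to the center. It does not decide the corresponding question on the flat torus or in the plane. We make no claim that the solutions are stable.
\end{remark}

\begin{proof}
Put
\[
D=L^{208},\qquad N=DL^{8(n+5)},\qquad \varpi(p)=2^{(|p|/D)^{1/8}} .
\]
Take $P$ large depending on $n$, and take $\sigma$ and $U$ from Theorems~\ref{T.approx} and \ref{T.inverse}. We first show that $A_N^{-1}$ is polynomially bounded with the weight $\varpi$.

1. The Fourier coefficients of $U$ in $(\tau,\theta)$ satisfy $\sum\jm^P\|U_{pm}\|_\infty\le C(P)$. Indeed this holds for $q$, $H$ and $\varphi$, and it defines an algebra norm. For $\varphi$ we use $\|\varphi_m\|_\infty\le C\|\nabla\varphi_m\|$, valid at nonzero angular frequency. So the truncation $U'$ of $U$ to $|m|\le L$ differs negligibly from $U$ in $L^\infty$. Let
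\[
A'=\Pi_N\cE'(U')\Pi_N={\mathcal D}+{\mathcal U},\qquad {\mathcal D}=i\omega\partial_\tau-\Delta .
\]
Then $\|{\mathcal U}\|\le12$ and $\|A'^{-1}\|\le2N^2L^{C_2+1}$.

Group the Fourier modes $(\pm p,\pm m)$ into \emph{sites} $(p,m)\in\N^2$, with the maximum distance. The operator ${\mathcal D}$ preserves sites, and ${\mathcal U}$ couples only sites at distance at most $2L$. Let $j_{m,l}$ be the positive zeros of $J_m$. Call $(p,m)$ \emph{singular} if $|p\omega-L^{-2}j_{m,l}^2|\le100$ for some $l$. At all other sites $\|{\mathcal D}^{-1}\|\le1/100$. We may assume $\omega>200$, so that each pair $(m,l)$ produces at most one singular site.

2. Call an interval ${\mathcal J}$ of length $L^3$ a \emph{barrier} if the $m$-coordinates of any two singular sites in ${\mathcal J}\times\N$ differ by more than $L^3$. We claim that $[Dj^8,D(j+1)^8)$ contains a barrier ${\mathcal J}_j$ for every $j\ge1$. This range contains at least $Dj^7L^{-3}$ disjoint intervals of length $L^3$. Each one that is not a barrier yields its own pair $(m,l)$ of the kind counted in Lemma~\ref{L.bessel} below, with $K=2\omega L^5$ and $R^2=CL^2Dj^8$. There are at most $L^{22}D^{7/8}j^7=Dj^7L^{-4}$ such pairs, which proves the claim.

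Because the singular sites of a barrier are so far apart, we can choose a $1$-Lipschitz function $p_j(m)$, with values in the middle half of ${\mathcal J}_j$, whose graph stays at distance at least $L^3/4$ from all singular sites. Let ${\mathcal C}$ be the set of sites with $|p-p_j(m)|\le4L$ for some $j$. A path of $L$ steps of ${\mathcal U}$ starting in ${\mathcal C}$ meets no singular site. Iterating the resolvent identity $L$ times therefore gives
\[
\|1_{\mathcal C}A'^{-1}\|\le\frac1{88}+(0.12)^L\|A'^{-1}\|\le\frac1{80}.
\]

3. Let $\Theta(p,m)=2^{\#\{j:\,p>p_j(m)\}}$. Then $\Theta$ is comparable to $\varpi(p)$, with absolute constants. The operator ${\mathcal P}=\Theta A'\Theta^{-1}-A'$ consists of the entries of ${\mathcal U}$ that cross one of the graphs, multiplied by $1$ or $-\frac12$. These form blocks with mutually orthogonal domains and mutually orthogonal ranges. So $\|{\mathcal P}\|\le12$ and ${\mathcal P}={\mathcal P}1_{\mathcal C}$. Hence $\|{\mathcal P}A'^{-1}\|<\frac12$, and
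\[
\|\Theta A'^{-1}\Theta^{-1}\|\le2\|A'^{-1}\| .
\]
The difference $A_N-A'$ has degree at most $2P$ in $\tau$, so it remains negligible with the weight $\varpi$. Using elliptic regularity we conclude that
\[
|\!|\!|A_N^{-1}F|\!|\!|\le N^4L^{C_2+2}\sum_p\varpi(p)\|F_p\|,\qquad\text{where}\quad |\!|\!|v|\!|\!|=\sum_p\varpi(p)\|v_p\|_{H^2}.
\]

4. The weight $\varpi$ is submultiplicative. So $|\!|\!|\cdot|\!|\!|$ is an algebra norm, uniformly in $L$, and $|\!|\!|U|\!|\!|\le C(P)L$. The residual $\cE(U)$ has degree at most $3P$ in $\tau$, and so it is negligible in the weighted norm. The exponents in Step 3 do not depend on $P$. For large $P$ the contraction principle therefore gives $v=\Pi_Nv$, vanishing on $\partial B$, with
\[
|\!|\!|v|\!|\!|\le L^{-10},\qquad \Pi_N\cE(\hat U)=0,\qquad \hat U=U+v .
\]
What remains is $\cE(\hat U)=(1-\Pi_N)(|\hat U|^2\hat U)$. This vanishes on $\partial B$, where $\hat U$ is independent of $\tau$, and
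\[
\sup_\tau\|\cE(\hat U)\|_{H^2}\le C(P)L^3/\varpi(N)=C(P)L^3\,2^{-L^{n+5}} .
\]

5. Let $u(x,s)$ solve $iu_s-\Delta u+(|u|^2-1)u=0$ in $B$, with boundary value $g$ and $u(\cdot,0)=\hat U(\cdot,0)$. Let $d=u-\hat U(\cdot,\omega s)$. The linear Schr\"odinger group is uniformly bounded on $H^2\cap H^1_0(B)$. The nonlinearity is Lipschitz in $d$ on the unit ball of this space, with constant $C(P)L^2$. By Duhamel's formula and Gronwall's inequality, $u$ exists for $|s|\le L^{n+2}$, and there
\[
\|d\|_{H^2}\le\exp\big(C(P)L^{n+4}\big)\,2^{-L^{n+5}}\le L^{-10}.
\]

6. Set $u^\e(x,t)=u(Lx,L^2t)$ and $a_\e=a$. Theorem~\ref{T.approx}(i) gives $|U-U^a|\le CL^{-1/2}$, and (ii) follows. The energy of $u$ is constant, so it equals the time average of $I[U]$ up to $o(1)$. By Theorem~\ref{T.approx}(iii) and \eqref{I0}, the excess energy is $\frac12\omega_*b^2+o(1)$. Since $a_*$ is fixed, $b^2$ is comparable to $\delta$. This proves (i).

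For (iii), let $v^\e(x)=U^a(Lx)$, for which $Jv^\e\to\pi\boldsymbol\delta_0$. We have
\[
Ju^\e-Jv^\e=\tfrac12\operatorname{curl}\big(i(u^\e-v^\e)\cdot\nabla(u^\e+v^\e)\big),
\]
and $u^\e=v^\e$ on $\partial\D$. By (i) and (ii), this difference is $O(\e^{1/2}|\log\e|^{1/2})$ in $C^1(\overline\D)^*$. Thus the limiting path is constant, although $\nabla W(0)=(-2\pi\delta,0)\ne0$.
\end{proof}

It remains to prove the counting estimate used in Step 2.

\begin{lemma}\label{L.bessel}
Let $K,R\ge1$. There are at most $CK^4R^{7/4}$ pairs $(m,l)$ with $m\ge0$ and $j_{m,l}\le R$ for which some $(m',l')\ne(m,l)$, $m'\ge0$, satisfies
\[
|m-m'|\le K,\qquad |j_{m,l}^2-j_{m',l'}^2|\le K .
\]
\end{lemma}

\begin{proof}
We have $j_{m,l}>m$, and consecutive zeros of $J_m$ are more than $3$ apart. By dyadic summation it suffices to count the zeros $j=j_{m,l}\in(R/2,R]$. If $R\le CK^{16}$, the trivial bound $CR^2$ is enough. Otherwise discard the $O(R^{7/4})$ pairs with $m\le R^{3/4}$ or $j-m\le R^{3/4}$.

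For a remaining pair, $j'=j_{m',l'}$ satisfies $|j-j'|\le2K/R$, so $m'\ne m$. By \eqref{debye}, both $\vartheta(m,j)$ and $\vartheta(m',j')$ lie within $CR^{-5/8}$ of $\frac{3\pi}4+\pi\Z$. Also $|\partial_x\vartheta|\le1$, $\partial_m\vartheta=-\arccos(m/x)$ and $\partial_m^2\vartheta=(x^2-m^2)^{-1/2}$. Hence
\[
(m'-m)\arccos(m/j)\in\pi\Z+O(K^2R^{-5/8}).
\]
So $m/j$ lies within $CK^2R^{-5/8}$ of one of $CK^2$ fixed numbers. For fixed $m\ge R^{3/4}$, this confines $j$ to $CK^2$ intervals of length $CK^2R^{5/8}$. Summing over $m\le R$ gives at most $CK^4R^{13/8}$ pairs.
\end{proof}

\end{document}
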